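# The dual Meyer–Pajor theorem and minimal sections of $\ell_p$-balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k$-dimensional subspace $H\subset\mathbb R^n$ the ratio $\operatorname{vol}_k(P_HB_p^n)/\operatorname{vol}_k(B_p^k)$ is nondecreasing in $p\in[1,\infty]$. This is the dual of the Meyer–Pajor theorem. It determines the maximal projections of $B_p^n$ in every dimension for $1\le p<2$, and it extends to $\ell_p$-sums of arbitrary convex bodies. We also prove the conjecture of Chasapis, Nayar and Tkocz on minimal planar sections of $B_p^n$ for all $0<p<2$, and we find the minimal codimension-two sections of the cross-polytope.

## 1. Introduction

Let $B_p^n$ be the unit ball of $\ell_p^n$. For a $k$-dimensional subspace $H\subset\mathbb R^n$ with orthogonal projection $P_H$, put
$$
S_H(p)=\frac{\operatorname{vol}_k(B_p^n\cap H)}{\operatorname{vol}_k(B_p^k)},\qquad
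R_H(p)=\frac{\operatorname{vol}_k(P_HB_p^n)}{\operatorname{vol}_k(B_p^k)} .
$$
Both ratios equal $1$ if $p=2$ or if $H$ is a coordinate subspace. The problem of finding their extrema over $H$ is surveyed in [NT].

### Projections

Meyer and Pajor [MP] proved in 1988 that $S_H$ is nondecreasing on $[1,\infty]$ for every $H$. Hence coordinate sections are maximal for $p\le2$ and minimal for $p\ge 2$. The case $p=\infty$ is Vaaler's theorem.

For projections, the following was known beyond the elementary case $k=1$.

- Barthe and Naor [BN] proved that $R_H$ is nondecreasing when $k=n-1$. Their proof rests on Cauchy's formula for hyperplane projections.
- For $p\ge2$ one has $R_H(p)\ge S_H(p)\ge1$ by [MP].
- The inequality $R_H(1)\le1$, a problem going back to Ball [Ba], was known for $k\le3$ (see [I1]). Ivanov [I2] proved it for all $k$ in 2026.

To my knowledge, for $2\le k\le n-2$ both the monotonicity and the bound $R_H(p)\le 1$ for $1<p<2$ were open.

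**Theorem A.** *Let $H\subset\mathbb R^n$ be a subspace of any dimension $k$ that is not a coordinate subspace. Then $R_H$ is strictly increasing on $[1,\infty]$. Consequently, for $1\le p<2$ and every $k$-dimensional subspace $H$,*
$$\operatorname{vol}_k(P_HB_p^n)\le\operatorname{vol}_k(B_p^k),$$
*with equality only for coordinate subspaces. The same holds for complex $\ell_p$-balls and complex subspaces.*

Theorem 2.1 below proves the monotonicity for $\ell_p$-sums of arbitrary convex bodies, which need not be symmetric.

### Minimal sections

Let $0<p<2$. The minimal hyperplane section of $B_p^n$ is orthogonal to $(1,\dots,1)$. This is due to Meyer and Pajor [MP] for $p=1$ and to Koldobsky [K] in general.

For $2\le k\le n-2$, the only solved case I know of is $p=1$, $k=2$. Define
$$
E_n=\Big\{\big(x_1\cos\tfrac{j\pi}{n}+x_2\sin\tfrac{j\pi}{n}\big)_{j=1}^n:\ x\in\mathbb R^2\Big\},
$$
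and call a plane *regular* if it is obtained from $E_n$ by permutations and sign changes of coordinates. Chasapis, Nayar and Tkocz [CNT], with a proof due to Nazarov, showed that regular planes give the minimal planar sections of $B_1^n$. They conjectured the same for all $0<p<2$. We prove their conjecture.

**Theorem B.** *Let $0<p<2$ and $n\ge2$. For every two-dimensional subspace $H\subset\mathbb R^n$,*
$$
\operatorname{vol}_2(B_p^n\cap H)\ \ge\ \frac n2\int_0^\pi\Big(\sum_{j=1}^n\big|\sin(\theta-\tfrac{j\pi}n)\big|^p\Big)^{-2/p}d\theta ,
$$
*with equality if and only if $H$ is regular.*

This follows from an inequality for all convex integral means (Theorem 3.1). That inequality also gives the least distortion of a linear embedding of $\ell_2^2$ into $\ell_p^n$.

For the cross-polytope we settle codimension two as well.

**Theorem C.** *Let $n\ge3$. For every subspace $H\subset\mathbb R^n$ of dimension $n-2$,*
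$$
S_H(1)\ \ge\ \frac{n\,4^n}{\pi}\int_1^\infty\frac{s\,ds}{(s+1)^{2n}-(s-1)^{2n}},
$$
*with equality if and only if $H^\perp$ is regular.*

The recent results on maximal sections for $p>2$ [BE, Cu] concern the other side of the problem and are not used here. We do not determine the minimal sections for $3\le k\le n-3$, or for $k=n-2\geq 3$ when $p\ne1$.

### Sources of the methods

The proof of Theorem A uses changes of variables of the kind introduced by Barthe [Bar] for the reverse Brascamp–Lieb inequality. It was suggested by Ivanov's comparison of simplices with Gaussian solid angles [I2]. We parametrise the projection exactly, by the points of least norm in the fibres, and then move these points by a contracting transport map.

The proof of Theorem B combines a finite Blaschke product with the linear programming bound for energy (see [CK]) and an idea from the maximum diversity theorem of Leinster and Meckes [LM]. The proof of Theorem C uses an inequality from Szegő's theory of orthogonal polynomials. We prove all of these ingredients in the form needed.

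## 2. Projections

Let $K_1,\dots,K_n\subset\mathbb R^m$ be convex bodies containing the origin in their interiors, with gauges $\|\cdot\|_{K_i}$. Their $\ell_p$-sum is
$$
\mathcal B_p=\big\{x\in(\mathbb R^m)^n:\ (\|x_1\|_{K_1},\dots,\|x_n\|_{K_n})\in B_p^n\big\}.
$$
Let $V=(V_1|\cdots|V_n)$ be a $k\times mn$ matrix of rank $k$, divided into $k\times m$ blocks.

**Theorem 2.1.** *The function*
$$
Z(p)=\frac{\Gamma(1+k/p)}{\Gamma(1+m/p)^{k/m}}\,\operatorname{vol}_k(V\mathcal B_p)
$$
*is nondecreasing on $[1,\infty]$. If the $K_i$ are Euclidean unit balls, it is strictly increasing unless $k=m\cdot\#\{i:V_i\ne0\}$.*

To deduce Theorem A, take $m=1$ and $K_i=[-1,1]$, and let the rows of $V$ be an orthonormal basis of $H$. Since $\operatorname{vol}_k(B_p^k)=2^k\Gamma(1+1/p)^k/\Gamma(1+k/p)$, we have $R_H=2^{-k}Z$. The exceptional case says exactly that $H$ is a coordinate subspace.

In the complex case take $m=2$ and let the $K_i$ be discs. A subspace of complex dimension $k$ has real dimension $2k$, and the unit ball of $\ell_p^k(\mathbb C)$ has volume $\pi^k\Gamma(1+2/p)^k/\Gamma(1+2k/p)$. So the same deduction applies.

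### Two lemmas

For $1<p<\infty$ and $t\ge0$ put
$$
\beta_p=\Gamma(1+m/p)^{1/m},\qquad W_p(t)=(\beta_pt)^p,\qquad \rho_p(t)=mt^{m-1}e^{-W_p(t)} .
$$
Then $\rho_p$ is a probability density on $(0,\infty)$. Given $p<q<\infty$, define an increasing bijection $\tau$ of $[0,\infty)$ by $\int_0^t\rho_p=\int_0^{\tau(t)}\rho_q$. It is smooth on $(0,\infty)$, and
$$
e^{-W_p(t)}=e^{-W_q(\tau(t))}\,\tau'(t)\Big(\frac{\tau(t)}t\Big)^{m-1}. \tag{1}
$$

**Lemma 2.2.** *For all $t>0$ we have $0<\tau'(t)<\tau(t)/t<1$.*

*Proof.* Fix $t_0>0$ and put $c=\tau(t_0)/t_0$. The probability densities $\rho_p(t)$ and $c\rho_q(ct)$ give the same mass to $(0,t_0)$, and hence also to $(t_0,\infty)$. Therefore
$$
L(t)=\log\frac{c\rho_q(ct)}{\rho_p(t)}=m\log c+(\beta_pt)^p-(\beta_qct)^q
$$
has a zero in each of these open intervals.

Since $p<q$, the function $L$ first strictly increases and then strictly decreases. It follows that $L(0)<0<L(t_0)$. The first inequality gives $c<1$. The second gives $\tau'(t_0)=\rho_p(t_0)/\rho_q(ct_0)=ce^{-L(t_0)}<c$. ∎

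**Lemma 2.3.** *Let $A,B$ be $N\times N$ matrices such that $B$ and $A-B$ are symmetric positive definite. Let $V$ be a $k\times N$ matrix of rank $k$. Then*
$$
\frac{\det(VBV^\top)}{\det(VAV^\top)}\ge\frac{\det B}{\det A},
$$
*and the inequality is strict if $k<N$.*

*Proof.* The matrix $C=A^{-1/2}BA^{-1/2}$ has its eigenvalues in $(0,1)$. The matrix $U=(VAV^\top)^{-1/2}VA^{1/2}$ has orthonormal rows, and the left side equals $\det(UCU^\top)$. By the Cauchy–Binet formula in an eigenbasis of $C$, this is a convex combination of products of $k$ eigenvalues of $C$. Each such product is at least $\det C$, and is strictly larger if $k<N$. ∎

### Proof of Theorem 2.1

**Step 1: reductions.** Deleting the indices with $V_i=0$ does not change $V\mathcal B_p$. So assume that every $V_i$ is nonzero.

For $p<q$ we have $\mathcal B_p\subset\mathcal B_q\subset n^{1/p-1/q}\mathcal B_p$, so $Z$ is continuous on $[1,\infty]$. For both assertions it therefore suffices to compare $Z(p)$ and $Z(q)$ when $1<p<q<\infty$.

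The quantity $Z(p)$ is also continuous in the bodies $K_i$. By the standard smooth approximation [S, §3.4], we may assume that the support function $h_i$ of $K_i$ is $C^2$ on $\mathbb R^m\setminus\{0\}$, with Hessian of rank $m-1$ there. Euclidean balls, including $[-1,1]$, already have this property. For $\xi\neq0$ we then have
$$
\|\nabla h_i(\xi)\|_{K_i}=1,\qquad\langle\nabla h_i(\xi),\xi\rangle=h_i(\xi)>0,\qquad\ker\nabla^2h_i(\xi)=\mathbb R\xi. \tag{2}
$$

Define
$$
F_p(x)=\sum_iW_p(\|x_i\|_{K_i}),\qquad G_p(y)=\min\{F_p(x):Vx=y\}=\big(\beta_p\|y\|_{V\mathcal B_p}\big)^p .
$$
Integration over the level sets of the gauge gives
$$
Z(p)=\int_{\mathbb R^k}e^{-G_p(y)}\,dy, \tag{3}
$$
and likewise for $q$.

**Step 2: two gradient maps.** Let $a=(W_p')^{-1}$ and $b=\tau\circ a$. Both are increasing bijections of $[0,\infty)$, smooth with positive derivative on $(0,\infty)$. Define $X,Y:(\mathbb R^m)^n\to(\mathbb R^m)^n$ by
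$$
X(\xi)_i=a(h_i(\xi_i))\,\nabla h_i(\xi_i),\qquad Y(\xi)_i=b(h_i(\xi_i))\,\nabla h_i(\xi_i),
$$
with value $0$ when $\xi_i=0$. These maps are the gradients of the convex, superlinear $C^1$ functions
$$\sum_i\int_0^{h_i(\xi_i)}a(s)\,ds\qquad\text{and}\qquad\sum_i\int_0^{h_i(\xi_i)}b(s)\,ds.$$

Where all $\xi_i\ne0$, the derivatives $A=DX(\xi)$ and $B=DY(\xi)$ are block diagonal. Put $t_i=a(h_i(\xi_i))$ and $d_i=a'(h_i(\xi_i))$. The blocks are
$$
A_i=d_i\,\nabla h_i\otimes\nabla h_i+t_i\nabla^2h_i,\qquad
B_i=\tau'(t_i)\,d_i\,\nabla h_i\otimes\nabla h_i+\tau(t_i)\nabla^2h_i .
$$
By (2), both quadratic forms are positive definite, and both split along the decomposition $\mathbb R^m=\mathbb R\xi_i\oplus(\nabla h_i)^\perp$. On the first summand the form $B_i$ is $\tau'(t_i)$ times the form $A_i$. On the second it is $\tau(t_i)/t_i$ times $A_i$.

Lemma 2.2 now shows that $A-B$ is positive definite. Moreover, (1) gives
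$$
e^{-F_p(X(\xi))}=e^{-F_q(Y(\xi))}\,\frac{\det B}{\det A}. \tag{4}
$$
Each summand of the two potentials has positive definite Hessian away from the origin of $\mathbb R^m$. So both potentials are strictly convex.

**Step 3: an exact formula for $Z(p)$.** Define maps of $\mathbb R^k$ by
$$
S(z)=VX(V^\top z),\qquad T(z)=VY(V^\top z).
$$
Since $V^\top$ is injective, these are gradients of strictly convex, superlinear $C^1$ functions. Hence they are bijections of $\mathbb R^k$.

Let $x=X(\xi)$ and let $x'$ be arbitrary. By (2) and the definition of $a$, we have $W_p'(\|x_i\|_{K_i})=h_i(\xi_i)$ and $\langle\xi_i,x_i\rangle=h_i(\xi_i)\|x_i\|_{K_i}$. Convexity of $W_p$ gives
$$
F_p(x')-F_p(x)\ge\sum_ih_i(\xi_i)\big(\|x'_i\|_{K_i}-\|x_i\|_{K_i}\big)\ge\langle\xi,x'-x\rangle .
$$
If $\xi=V^\top z$ and $Vx'=Vx$, the last expression vanishes. Thus $X(V^\top z)$ minimises $F_p$ in its fibre, that is,
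$$
G_p(S(z))=F_p(X(V^\top z)). \tag{5}
$$

Let $\Omega=\{z:V_i^\top z\ne0\text{ for all }i\}$. This is a nonempty open set on which $S$ and $T$ are $C^1$, with derivatives $VAV^\top$ and $VBV^\top$. Here $A$ and $B$ are evaluated at $V^\top z$.

The set $S(\mathbb R^k\setminus\Omega)$ is null. To see this, fix a nonempty set $J$ of indices, and consider the points $z$ for which $V_i^\top z=0$ exactly when $i\in J$. They form a relatively open subset of a proper linear subspace. The restriction of $S$ to this subset is $C^1$, because the terms with $i\in J$ vanish on it. So its image is null.

By (3), (5) and a change of variables,
$$
Z(p)=\int_\Omega e^{-F_p(X(V^\top z))}\det(VAV^\top)\,dz. \tag{6}
$$

**Step 4: comparison.** The definition of $G_q$ gives $G_q(T(z))\le F_q(Y(V^\top z))$. We use this and the injectivity of $T$, then Lemma 2.3, and finally (4) and (6):
$$
\begin{aligned}
Z(q)&\ge\int_\Omega e^{-F_q(Y(V^\top z))}\det(VBV^\top)\,dz\\
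&\ge\int_\Omega e^{-F_q(Y(V^\top z))}\,\frac{\det B}{\det A}\,\det(VAV^\top)\,dz=Z(p).
\end{aligned}
$$
If $k<mn$, the second inequality is strict. This proves Theorem 2.1, and with it Theorem A. ∎

## 3. Planar sections

Let $\mathbb T$ be the unit circle in $\mathbb C$, with normalised arc length $\sigma$. Fix $n\ge2$. A *configuration* consists of points $z_1,\dots,z_n\in\mathbb T$, not necessarily distinct, and weights $w_j\ge0$ with $\sum w_j=1$. It is *regular* if all $w_j=1/n$ and the $z_j$ are the vertices of a regular $n$-gon.

For $0<p<2$ put
$$
f(z)=\sum_{j=1}^nw_j|z-z_j|^p,\qquad f_*(z)=\frac1n\sum_{j=1}^n|z-e^{2\pi ij/n}|^p .
$$

**Theorem 3.1.** *Let $\Phi$ be a convex $C^1$ function on an interval containing the ranges of $f$ and $f_*$. Then*
$$\int_{\mathbb T}\Phi(f)\,d\sigma\ge\int_{\mathbb T}\Phi(f_*)\,d\sigma .$$
*If $\Phi$ is strictly convex, equality holds if and only if the configuration is regular.*

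We first study Poisson kernels. For $0<r<1$ and $z\in\mathbb T$ let
$$
\mathcal P_r(z)=\frac{1-r^2}{|1-rz|^2}=\sum_{l\in\mathbb Z}r^{|l|}z^l,\qquad U_r(z)=\sum_jw_j\mathcal P_r(z\bar z_j).
$$
For the $n$th roots of unity with equal weights, $U_r(z)=\mathcal P_{r^n}(z^n)$.

The first lemma is a weighted form of the linear programming bound [CK], with an explicit auxiliary function.

**Lemma 3.2.** *For every configuration,*
$$\sum_jw_jU_r(z_j)\ge\frac{1+r^n}{1-r^n},$$
*with equality exactly for regular configurations.*

*Proof.* Let $D(z)=1+z+\dots+z^{n-1}$ and $\kappa=D(r)D(1/r)$. For $z\in\mathbb T$,
$$
\kappa-|D(z)|^2=\sum_{l=1}^{n-1}(n-l)(r^l+r^{-l}-z^l-z^{-l})=\sum_{l=1}^{n-1}(n-l)r^{-l}|1-r^lz^l|^2 .
$$
Multiplying by $\mathcal P_r$ gives $\kappa\mathcal P_r=|D|^2\mathcal P_r+h$, where
$$
h(z)=(1-r^2)\sum_{l=1}^{n-1}(n-l)r^{-l}\,\big|1+rz+\dots+(rz)^{l-1}\big|^2 .
$$
This is a trigonometric polynomial of degree less than $n$ with nonnegative coefficients $\hat h(l)$. Hence
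$$
\sum_{i,j}w_iw_jh(z_i\bar z_j)=\sum_l\hat h(l)\Big|\sum_jw_jz_j^l\Big|^2\ge\hat h(0).
$$
Keeping only the diagonal terms, we also have
$$
\sum_{i,j}w_iw_j\,|D(z_i\bar z_j)|^2\,\mathcal P_r(z_i\bar z_j)\ge n^2\mathcal P_r(1)\sum_jw_j^2\ge n\mathcal P_r(1).
$$
A regular configuration gives equality in both estimates. It therefore minimises $\sum_jw_jU_r(z_j)$, and its value is $\mathcal P_{r^n}(1)=\frac{1+r^n}{1-r^n}$.

Conversely, equality in the second estimate forces $w_j=1/n$ for all $j$ and $D(z_i\bar z_j)=0$ for $i\ne j$. So the configuration is regular. ∎

The same bound holds for the harmonic mean of the values $U_r(z_j)$. The passage from one mean to the other is an instance of the Leinster–Meckes theorem [LM].

**Lemma 3.3.** *For every configuration,*
$$\sum_j\frac{w_j}{U_r(z_j)}\le\frac{1-r^n}{1+r^n},$$
*with equality exactly for regular configurations.*

*Proof.* Fix the points, and let $M_{ij}=\mathcal P_r(z_i\bar z_j)$. This matrix is symmetric with positive entries. Let $w$ be any maximiser of
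$$\mathcal D(w)=\sum_j \frac{w_j}{(Mw)_j}$$
on the simplex of weights. Since $\mathcal D$ is homogeneous of degree zero, $\partial_j\mathcal D(w)=0$ whenever $w_j>0$. That is,
$$
\frac1{(Mw)_j}=\sum_i\frac{M_{ji}w_i}{(Mw)_i^2}\qquad\text{whenever }w_j>0 .
$$
Among these indices choose $j$ for which $\lambda=(Mw)_j$ is largest. The right side is then at least $(Mw)_j/\lambda^2=1/\lambda$, which is the left side. Since all $M_{ji}>0$, it follows that $(Mw)_i=\lambda$ whenever $w_i>0$.

Thus $\mathcal D(w)=1/\lambda=1/\langle Mw,w\rangle$, and Lemma 3.2 gives the bound. A configuration attaining the bound is itself a maximiser, so it gives equality in Lemma 3.2 and is regular. Regular configurations clearly attain the bound. ∎

Next we associate a Blaschke product with the configuration, by the classical Herglotz–Clark construction:
$$
F(\zeta)=\sum_jw_j\frac{z_j+\zeta}{z_j-\zeta},\qquad \Theta=\frac{F-1}{F+1}.
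$$
We have $F(0)=1$ and $\operatorname{Re}F(rz)=U_r(z)>0$. On $\mathbb T$, the function $F$ is purely imaginary or infinite. So $\Theta$ is holomorphic near the closed disc, maps the open disc and $\mathbb T$ into themselves, and satisfies $\Theta(0)=0$. In particular $\int\Theta^l\,d\sigma=0$ for all $l\ge1$, which means that $\Theta$ preserves $\sigma$.

**Lemma 3.4.** *Let $g:\mathbb T\to\mathbb R$ be continuous, with $g(e^{i\theta})$ even in $\theta$ and nondecreasing on $[0,\pi]$. Then*
$$
\int_{\mathbb T}U_r\cdot(g\circ\Theta)\,d\sigma\le\int_{\mathbb T}\mathcal P_{r^n}\,g\,d\sigma .
$$
*The inequality is strict if $g$ is nonconstant and the configuration is not regular.*

*Proof.* Let $\tilde g$ be the harmonic extension of $g$ to the disc. Then $\tilde g\circ\Theta$ is the harmonic extension of $g\circ\Theta$. So the claim reads
$$
\sum_jw_j\,\tilde g(\Theta(rz_j))\le\tilde g(r^n).
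$$

Map the disc to the right half-plane by $\zeta\mapsto\frac{1+\zeta}{1-\zeta}=x+iy$. The point $e^{i\theta}$ goes to $i\cot(\theta/2)$. Thus $g$ becomes an even function of $y$ that is nonincreasing in $|y|$. We can write this function as $g(1)+\mu((|y|,\infty))$, where $\mu$ is a finite positive measure on $(0,\infty)$. The Poisson formula for the half-plane gives
$$
\tilde g(\zeta)=g(1)+\int_0^\infty\frac1\pi\int_{-s}^s\frac{x\,dt}{x^2+(t-y)^2}\,d\mu(s).
$$
For fixed $x$, the inner integral is largest at $y=0$. Therefore
$$
\tilde g(\zeta)\le\psi(1/x),\qquad\text{where}\quad\psi(u)=g(1)+\frac2\pi\int_0^\infty\arctan(su)\,d\mu(s),
$$
with equality for real $\zeta$. The function $\psi$ is concave and nondecreasing on $(0,\infty)$. It is strictly increasing if $g$ is nonconstant.

For $\zeta=\Theta(rz_j)$ we have $x=\operatorname{Re}F(rz_j)=U_r(z_j)$. By Jensen's inequality and Lemma 3.3,
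$$
\sum_jw_j\tilde g(\Theta(rz_j))\le\psi\Big(\sum_j\frac{w_j}{U_r(z_j)}\Big)\le\psi\Big(\frac{1-r^n}{1+r^n}\Big)=\tilde g(r^n).
$$
The assertion about strictness follows from the equality case of Lemma 3.3. ∎

*Proof of Theorem 3.1.* Since $0<p<2$,
$$
x^{p/2}=\frac{\sin(\pi p/2)}{\pi}\int_0^\infty\frac{x}{x+s}\,s^{p/2-1}\,ds\qquad(x\ge0).
$$
Take $x=|1-z|^2$ and substitute $s=(1-r)^2/r$. Using $|1-rz|^2=(1-r)^2+r|1-z|^2$, we obtain
$$
|1-z|^p=\int_0^1\Big(1-\frac{1-r}{1+r}\mathcal P_r(z)\Big)\,d\nu(r).
$$
Here the integrand is nonnegative, and $\nu$ has a positive density on $(0,1)$. Consequently $f_*(z)=\varphi(z^n)$, where
$$
f=\int_0^1\Big(1-\frac{1-r}{1+r}U_r\Big)d\nu(r),\qquad
\varphi=\int_0^1\Big(1-\frac{1-r}{1+r}\mathcal P_{r^n}\Big)d\nu(r). \tag{7}
$$
The function $\varphi(e^{i\theta})$ is continuous and even. By (7) it is strictly increasing on $[0,\pi]$. So $g=\Phi'\circ\varphi$ satisfies the hypotheses of Lemma 3.4, and $g$ is nonconstant if $\Phi$ is strictly convex.

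By convexity,
$$\Phi(f)\ge\Phi(\varphi\circ\Theta)+(g\circ\Theta)(f-\varphi\circ\Theta).$$
Integrate this, using that both $\Theta$ and $z\mapsto z^n$ preserve $\sigma$:
$$
\begin{aligned}
\int\Phi(f)\,d\sigma-\int\Phi(f_*)\,d\sigma&\ge\int f\cdot(g\circ\Theta)\,d\sigma-\int\varphi g\,d\sigma\\
&=\int_0^1\frac{1-r}{1+r}\Big[\int\mathcal P_{r^n}g\,d\sigma-\int U_r\cdot(g\circ\Theta)\,d\sigma\Big]d\nu(r).
\end{aligned}
$$
Fubini's theorem applies because $g$ is bounded and the integrands in (7) are nonnegative with bounded integrals.

By Lemma 3.4 the bracket is nonnegative. It is positive for every $r$ if $\Phi$ is strictly convex and the configuration is not regular. For a regular configuration, $f$ is a rotation of $f_*$, so equality holds. ∎

### From the circle to planes

Given a plane $E\subset\mathbb R^n$, choose a linear isometry $x\mapsto(\langle v_j,x\rangle)_{j=1}^n$ of $\mathbb R^2$ onto $E$. Let $z_j=e^{2i\theta_j}$, where $(\cos\theta_j,\sin\theta_j)$ is perpendicular to $v_j$. Then
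$$
\sum_j|v_j|^2=2,\qquad|\langle v_j,(\cos\theta,\sin\theta)\rangle|=\tfrac12|v_j|\,|e^{2i\theta}-z_j|. \tag{8}
$$
The plane $E$ is regular exactly when all $|v_j|$ are equal and the $z_j$ form a regular $n$-gon. Indeed, these conditions say that $v_j=\sqrt{2/n}\,(\cos\frac{j\pi}n,\sin\frac{j\pi}n)$, up to order, signs and an orthogonal map of $\mathbb R^2$.

*Proof of Theorem B.* Apply (8) to $E=H$. Put $\Lambda=\sum_j|v_j|^p$ and $w_j=|v_j|^p/\Lambda$. The corresponding function $f$ is positive because the $v_j$ span $\mathbb R^2$. In polar coordinates,
$$
\operatorname{vol}_2(B_p^n\cap H)=4\pi\,\Lambda^{-2/p}\int_{\mathbb T}f^{-2/p}\,d\sigma .
$$
By Hölder's inequality, $\Lambda\le n(2/n)^{p/2}$, with equality exactly when all $|v_j|$ are equal. By Theorem 3.1 with $\Phi(t)=t^{-2/p}$, the integral is smallest exactly for regular configurations. Both equalities hold together exactly when $H$ is regular. Substituting these values gives the stated minimum. ∎

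**Corollary 3.5.** *Let $0<p<2$ and $n\geq 2$. Every injective linear map $T:\mathbb R^2\to\mathbb R^n$ satisfies*
$$
\frac{\max_{|x|=1}\|Tx\|_p}{\min_{|x|=1}\|Tx\|_p}\ \ge\ \left(\frac{\sum_{j=1}^n\sin^p\frac{(2j-1)\pi}{2n}}{\sum_{j=1}^{n-1}\sin^p\frac{j\pi}n}\right)^{1/p},
$$
*with equality for the map defining $E_n$.*

*Proof.* Apply Theorem 3.1 to $\Phi(t)=(t-\max f)_+^2$ and to $\Phi(t)=(\min f-t)_+^2$. This gives
$$\max f\ge\max f_*=\varphi(-1),\qquad\min f\le\min f_*=\varphi(1).$$
The second identity in (8) holds for arbitrary vectors $v_j$. So on the unit circle, $\|Tx\|_p^p$ is a constant multiple of $f(e^{2i\theta})$ for some configuration. The stated bound is $(\varphi(-1)/\varphi(1))^{1/p}$. ∎

For equal weights and $p\le1$, the inequality $\max f\ge\max f_*$ also follows from the polarization theorem of Hardin, Kendall and Saff [HKS]; see [AN].

## 4. Codimension two

**Lemma 4.1.** *Let $Q(z)=q_0+q_1z+\dots+q_nz^n$, $n\ge1$, have no zeros in the closed unit disc. Then $|q_n|<|q_0|$ and*
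$$
\int_{\mathbb T}\frac{d\sigma}{|Q|^2}\ge\frac1{|q_0|^2-|q_n|^2},
$$
*with equality if and only if $q_1=\dots=q_{n-1}=0$.*

*Proof.* Let $Q^*(z)=\sum_l\bar q_{n-l}z^l$, so that $Q^*=z^n\overline Q$ on $\mathbb T$. The functions $1/Q$ and $Q^*/Q$ are orthogonal in $L^2(\sigma)$, because $\int z^n/Q\,d\sigma=0$. The second function has norm $1$. Their means are $1/q_0$ and $\bar q_n/q_0$.

Bessel's inequality for the constant function $1$ gives
$$
\frac{1}{|q_0|^2\,\|1/Q\|_2^2}+\frac{|q_n|^2}{|q_0|^2}\le1 .
$$
This proves both inequalities.

If equality holds, then $1$ is a linear combination of the two functions, so $Q=\alpha+\beta Q^*$ with $|\beta|=|q_n/q_0|<1$. For $0<l<n$ we get $|q_l|=|\beta||q_{n-l}|=|\beta|^2|q_l|$, and hence $q_l=0$. The converse follows by expanding $1/(q_0+q_nz^n)$ in a geometric series. ∎

*Proof of Theorem C.* Apply (8) to $E=H^\perp$. The marginal of $e^{-\|x\|_1}$ on $H^\perp$ is continuous, and its Fourier transform is $2^n\prod_j(1+\langle v_j,y\rangle^2)^{-1}$. This is integrable because two of the $v_j$ are linearly independent. Fourier inversion at the origin, together with $\int_He^{-\|x\|_1}dx=2^{n-2}S_H(1)$, gives
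$$
S_H(1)=\frac1{\pi^2}\int_{\mathbb R^2}\prod_{j=1}^n\frac{1}{1+\langle v_j,y\rangle^2}\,dy. \tag{9}
$$
We minimise the average of the integrand over each circle $|y|=\varrho>0$.

Put $s_j=(1+\varrho^2|v_j|^2)^{1/2}$. For $y=\varrho(\cos\theta,\sin\theta)$ and $z=e^{2i\theta}$, (8) gives
$$
1+\langle v_j,y\rangle^2=1+\frac{s_j^2-1}4|z-z_j|^2=\Big|\frac{s_j+1}2-\frac{s_j-1}2\,z\bar z_j\Big|^2 .
$$
The average is therefore $\int|Q|^{-2}d\sigma$, where
$$Q(z)=\prod_j\Big(\frac{s_j+1}2-\frac{s_j-1}2z\bar z_j\Big)$$
has no zeros in the closed disc.

Let $e_l$ be the $l$th elementary symmetric polynomial in $s_1,\dots,s_n$, with $e_0=1$. The extreme coefficients of $Q$ satisfy
$$
4^n\big(|q_0|^2-|q_n|^2\big)=\prod_j(s_j+1)^2-\prod_j(s_j-1)^2=4\Big(\sum_{l\text{ even}}e_l\Big)\Big(\sum_{l\text{ odd}}e_l\Big).
$$
By (8), the quadratic mean of the $s_j$ is $s=(1+2\varrho^2/n)^{1/2}$. The Maclaurin and Cauchy–Schwarz inequalities give $e_l\le\binom nls^l$. For $l=1$, equality requires all the $s_j$ to be equal. Lemma 4.1 now yields
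$$
\int_{\mathbb T}\frac{d\sigma}{|Q|^2}\ge\frac{4^n}{(s+1)^{2n}-(s-1)^{2n}}. \tag{10}
$$

Equality holds in (10) exactly when all $|v_j|$ are equal and $Q=q_0+q_nz^n$. When the $|v_j|$ are equal, the zeros of $Q$ are $\frac{s+1}{s-1}z_j$, so the second condition says that the $z_j$ form a regular $n$-gon. Thus, for each $\varrho>0$, equality holds exactly when $H^\perp$ is regular.

Inserting (10) into (9) and using $\varrho\,d\varrho=\frac n2s\,ds$ completes the proof. ∎

## References

[AN] G. Ambrus, S. Nietert, *Polarization, sign sequences and isotropic vector systems*, Pacific J. Math. 303 (2019); arXiv:1904.10360.

[Ba] K. Ball, *Mahler's conjecture and wavelets*, Discrete Comput. Geom. 13 (1995), 271–277.

[Bar] F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998), 335–361.

[BN] F. Barthe, A. Naor, *Hyperplane projections of the unit ball of $\ell_p^n$*, Discrete Comput. Geom. 27 (2002), 215–226.

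[BE] S. Brazitikos, A. Eskenazis, *The dimension-free threshold for maximal sections of $\ell_p$*, arXiv:2611.07619.

[CNT] G. Chasapis, P. Nayar, T. Tkocz, *Slicing $\ell_p$-balls reloaded: stability, planar sections in $\ell_1$*, Ann. Probab. 50 (2022); arXiv:2109.05645.

[CK] H. Cohn, A. Kumar, *Universally optimal distribution of points on spheres*, J. Amer. Math. Soc. 20 (2007), 99–148.

[Cu] *Maximal sections of the cube*, preprint, arXiv:2611.30144.

[HKS] D. Hardin, A. Kendall, E. Saff, *Polarization optimality of equally spaced points on the circle for discrete potentials*, Discrete Comput. Geom. 50 (2013); arXiv:1208.5261.

[I1] G. Ivanov, *On the volume of projections of the cross-polytope*, Discrete Math. 344 (2021); arXiv:1808.09165.

[I2] G. Ivanov, *The maximal volume of projections of the cross-polytope*, arXiv:2607.12072.

[K] A. Koldobsky, *An application of the Fourier transform to sections of star bodies*, Israel J. Math. 106 (1998), 157–164.

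[LM] T. Leinster, M. Meckes, *Maximizing diversity in biology and beyond*, Entropy 18 (2016), article 88.

[MP] M. Meyer, A. Pajor, *Sections of the unit ball of $\ell_p^n$*, J. Funct. Anal. 80 (1988), 109–123.

[NT] P. Nayar, T. Tkocz, *Extremal sections and projections of certain convex bodies: a survey*, in Harmonic Analysis and Convexity, De Gruyter, 2023; arXiv:2210.00885.

[S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.
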